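\documentclass[12pt,oneside]{article}
\usepackage{amssymb,amsmath}
\usepackage[english]{babel}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FFF}{\mathcal{F}}
\newcommand{\PPP}{\mathcal{P}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eop}{\hspace*{\fill}$\boxtimes$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{corl}{Corollary}
\begin{document}

\title{Lattice points on curved hypersurfaces of finite smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We settle two questions on how the number of lattice points on a dilated
hypersurface depends on its smoothness. First, no finite number of
derivatives suffices for Schmidt's conjectural bound $N^{1+\epsilon}$ for
surfaces of non-zero Gaussian curvature in $\RR^3$: for every $k\ge3$ there
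is a negatively curved $C^k$ surface with exponent at least $1+2/(4k-3)$.
Second, for convex hypersurfaces of positive curvature in $\RR^d$, $d\ge3$,
any H\"older condition on the second derivatives gives a power saving over
the theorem of Andrews (1963). For $C^3$ surfaces in $\RR^3$ the exponent
drops from $3/2$ to $51/35$.
\end{abstract}

\section{Introduction}

Throughout, $S$ is a compact hypersurface in $\RR^d$, possibly with
boundary, and $N\ge1$ is a real parameter. We write
$$
Z(S,N):=\#(NS\cap\ZZ^d)
$$
for the number of lattice points on the dilate $NS$. We call $S$
\emph{curved} if it is of class $C^2$ and its Gaussian curvature vanishes
nowhere. A curved hypersurface that bounds a convex body will be called an
\emph{ovaloid}. The letter $\epsilon$ denotes an arbitrarily small positive
number, on which implied constants may depend.

For convex curves in the plane, Jarn\'{\i}k \cite{Jarnik} proved in 1926
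that $Z(S,N)\ll N^{2/3}$. Swinnerton-Dyer \cite{SD} discovered that a third
derivative lowers the exponent to $3/5+\epsilon$, and Schmidt
\cite{Schmidt} gave a uniform version of this result. Bombieri and Pila
\cite{BP} obtained the optimal exponent $1/2+\epsilon$ for $C^\infty$
curves. Very recently Chen, Xi and Yang \cite{CXY} showed that four
derivatives are enough for the optimal exponent, and that three give
$4/7+\epsilon$. Thus in the plane a little smoothness beyond $C^2$ improves
on convexity, and a finite amount of it gives the best possible bound.

In higher dimensions the counterpart of Jarn\'{\i}k's theorem is due to
Andrews \cite{Andrews}. It states that every strictly convex $S$ satisfies
\begin{equation}\label{e:andrews}
Z(S,N)\ll N^{d-2+\frac{2}{d+1}}.
\end{equation}
Schmidt \cite{Schmidt} studied curved hypersurfaces, convex or not. The
conjecture that bears his name predicts that, for $d\ge3$ and $S$ smooth
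and curved,
\begin{equation}\label{e:schmidt}
Z(S,N)\ll N^{d-2+\epsilon}.
\end{equation}
It is most often quoted for ovaloids; see \cite{IT}. For $C^\infty$
ovaloids, estimates for the lattice point discrepancy improve on
(\ref{e:andrews}). For instance, the work of Guo \cite{Guo} gives the
exponent $231/158$ when $d=3$. These estimates use derivatives of high
order. In the opposite direction, constructions in the style of Jarn\'{\i}k
produce the exponent
\begin{equation}\label{e:generic}
\frac{d(d-1)}{d-1+k}
\end{equation}
in the class $C^k$; see Cairo and Zhang \cite{CZ} and Gottlieb Fenves
\cite{GF}. This agrees with (\ref{e:andrews}) when $k=2$, and it is
compatible with (\ref{e:schmidt}) for all $d\ge3$ as soon as $k\ge4$.

The planar theory therefore raises two questions. Does (\ref{e:schmidt})
hold for all curved hypersurfaces of class $C^k$, once $k$ is large enough?
And does a third derivative improve on (\ref{e:andrews}) when $d\ge3$? We
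show that the answer to the first question is negative for $d=3$, and that
the answer to the second is positive for every $d\ge3$.

\subsection{Main results and corollaries}

\noindent\textbf{Lower bounds.} Our examples are small perturbations of a
hyperbolic paraboloid.

\begin{theorem}\label{th1}
{\rm(i)} Let $k\ge3$ be an integer and let $\omega:\NN\to\RR^+$ tend to
infinity. There is a function $f\in C^k([0,1]^2)$ whose graph $S$ has
strictly negative Gaussian curvature and satisfies
$$
Z(S,N)\ge \frac{N^{1+\frac{2}{4k-3}}}{\omega(N)}
$$
for infinitely many $N\in\NN$.

{\rm(ii)} Let $\eta:\NN\to\RR^+$ tend to zero. There is a function
$f\in C^\infty([0,1]^2)$ whose graph $S$ has strictly negative Gaussian
curvature and satisfies $Z(S,N)\ge N^{1+\eta(N)}$ for infinitely many
$N\in\NN$.
\end{theorem}

\begin{corl}\label{cor1}
There is no integer $k$ such that {\rm(\ref{e:schmidt})} holds for all
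curved $C^k$ surfaces in $\RR^3$.
\end{corl}

So the $C^4$ theorem of \cite{CXY} has no analogue for curved surfaces. For
every $k\ge3$ the exponent in Theorem~\ref{th1} is larger than the value
$6/(k+2)$ given by (\ref{e:generic}). For $k=3$ it is $11/9$ in place of
$6/5$, and for $k=4$ it is $15/13$ in place of $1$. Part (ii) shows that,
even for $C^\infty$ surfaces, the factor $N^\epsilon$ in (\ref{e:schmidt})
cannot be replaced by any prescribed function of size $N^{o(1)}$.

\bigskip

\noindent\textbf{Upper bounds.} For $0<\alpha\le1$ we say that $S$ is of
class $C^{2,\alpha}$ if it is locally the graph of a function whose second
derivatives are H\"older continuous with exponent $\alpha$. The next result
extends Swinnerton-Dyer's phenomenon to all dimensions and to all of these
classes.

\begin{theorem}\label{th2}
Let $d\ge3$ and $0<\alpha\le1$, and let $S\subset\RR^d$ be an ovaloid of
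class $C^{2,\alpha}$. Then for all real $N\ge1$
\begin{equation}\label{e:th2}
Z(S,N)\ll_{S,\epsilon} N^{d-2+\frac{16}{8(d+1)+\alpha d}+\epsilon}.
\end{equation}
\end{theorem}

Formally setting $\alpha=0$ recovers the exponent in (\ref{e:andrews}).
Hence that exponent is attained in no class $C^{2,\alpha}$ with $\alpha>0$.
In dimension three we obtain the following.

\begin{corl}\label{cor2}
Every $C^3$ ovaloid $S\subset\RR^3$ satisfies
$Z(S,N)\ll N^{51/35+\epsilon}$.
\end{corl}

We know of no earlier exponent below $3/2$ for this class. Note also that
$51/35=1.457\ldots$ is smaller than the exponent $231/158=1.462\ldots$
which follows from \cite{Guo} for $C^\infty$ ovaloids.

We do not settle Schmidt's conjecture for $C^\infty$ surfaces. Also, the
surfaces in Theorem~\ref{th1} are not convex, so it remains possible that
finitely many derivatives suffice for (\ref{e:schmidt}) in the case of
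ovaloids. We do not claim that the exponents in either theorem are optimal.

\section{Lower bounds: Proof of Theorem~\ref{th1}}

As in the constructions of Jarn\'{\i}k type \cite{CZ,GF,Jarnik}, we correct
a given surface on many disjoint small patches. Here, however, each patch
is made to contain a whole segment of a line rich in lattice points, rather
than a single point.

\subsection{Reduction of Theorem~\ref{th1} to a single dilation}

For $\varphi\in C^\infty(\RR^2)$ let $\|\varphi\|_k$ be the largest
supremum norm of a partial derivative of $\varphi$ of order at most $k$.

\begin{prop}\label{prop1}
There are constants $C_k\ge1$, $k\in\NN$, with the following property. For
every open interval $I\subset(0,1)$ there are $c(I)>0$ and $h_0(I)\ge1$
such that, for every real $h\ge h_0(I)$ and every prime $N\ge h^4$, there
is a function $\varphi\in C^\infty(\RR^2)$ supported in $(0,1)\times I$ for
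which
\begin{equation}\label{e:norm}
\|\varphi\|_k\le C_k\,h^{2k-3/2}N^{-1}\qquad\text{for all }k\in\NN,
\end{equation}
and the surface
$$
\big\{(u,\,v,\,uv+\varphi(u,v)):\ 0<u<1,\ v\in I\big\}
$$
contains at least $c(I)Nh$ points of $N^{-1}\ZZ^3$.
\end{prop}

Let us first deduce Theorem~\ref{th1}. Fix pairwise disjoint open intervals
$I_1,I_2,\ldots$ in $(0,1)$. Put $k_j:=k$ for part (i) and $k_j:=j+2$ for
part (ii). For a prime $N_j$ define $h_j$ by
$$
C_{k_j}\,h_j^{2k_j-3/2}N_j^{-1}=\frac{2^{-j}}{10}.
$$
If $N_j$ is large then $h_j\ge h_0(I_j)$, and $N_j\ge h_j^4$ because
$2k_j-3/2>4$. Let $\varphi_j$ be the function supplied by
Proposition~\ref{prop1} for $I_j$, $h_j$ and $N_j$, and set
$$
f(u,v):=uv+\sum_{j=1}^\infty\varphi_j(u,v).
$$
We have $\|\varphi_j\|_{k_j}\le 2^{-j}/10$. So the series converges in
$C^k$ in case (i), and with all its derivatives in case (ii). In both cases
$$
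f_{uu}f_{vv}-f_{uv}^2\le \frac1{100}-\frac{81}{100}<0,
$$
and the graph $S$ of $f$ over $[0,1]^2$ is negatively curved.

Over $(0,1)\times I_j$ the function $f$ equals $uv+\varphi_j$. Therefore
$$
Z(S,N_j)\ge c(I_j)N_jh_j=c_j\,N_j^{1+\frac{2}{4k_j-3}},
$$
where $c_j>0$ does not depend on $N_j$. It remains to choose the primes
$N_j$ increasing and so large that $\omega(N_j)\ge1/c_j$ in case (i), or
that $c_jN_j^{2/(4k_j-3)}\ge N_j^{\eta(N_j)}$ in case (ii). This proves
Theorem~\ref{th1}, subject to Proposition~\ref{prop1}.

\subsection{Proof of Proposition~\ref{prop1}}

We assume throughout that $h$ is large in terms of $I$, and put
$$
T:=h^{1/2},\qquad r:=2^{-9}h^{-2}.
$$
Let $\FFF$ be the set of reduced fractions $a/b$ with $h\le b\le 2h$ that
lie in the middle third of $I$. Then $\#\FFF\gg_I h^2$, and distinct
elements of $\FFF$ differ by at least $1/(4h^2)$.

Fix $a/b\in\FFF$. Call a pair of integers $(y,m)$ \emph{admissible} if the
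number $e=e(y):=by-aN$ satisfies
$$
bT\le e\le 2bT\qquad\text{and}\qquad e/3\le m\le 2e/3.
$$
The \emph{centre} of such a pair is the point
$$
(u_0,v_0):=(m/e,\ y/N).
$$
The number of possible $y$ lies between $T-1$ and $T+1$. Hence there are at
least $(T-1)(bT/3-1)\ge h^2/4$ admissible pairs.

\begin{lemma}\label{lem1}
For each $a/b\in\FFF$ there are at least $h^2/8$ admissible pairs such that
the corresponding numbers $m/e$ differ from one another by at least $r$.
\end{lemma}

\noindent\textit{Proof.} Call two distinct admissible pairs $(y,m)$ and
$(y',m')$ \emph{close} if $|m/e-m'/e'|<r$, where $e'=e(y')$. Close pairs
have $y\ne y'$, since $1/e\ge1/(4hT)>r$.

Fix $y\ne y'$ and let $g:=\gcd(e,e')$. As $N$ is a prime larger than $b$,
we have $\gcd(e,b)=\gcd(aN,b)=1$. Since $g$ divides $e-e'=b(y-y')$, it
follows that $g\le|y-y'|\le T$. For close pairs the integer $me'-m'e$ is a
multiple of $g$, and
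$$
|me'-m'e|<ree'\le 16\,r h^2T^2=h/32.
$$
So it takes at most $h/(16g)+1$ values. Each value determines $m$ modulo
$e/g$, which leaves at most $g$ choices for $m$, and $m$ then determines
$m'$. Thus at most $h/16+T$ close couples arise from $y$ and $y'$.

There are at most $T(T+1)/2\le h$ unordered choices of $\{y,y'\}$. Hence
the total number of close couples is at most $h^2/16+h^{3/2}\le h^2/8$. We
discard one member of each. \eop

Keep the pairs selected in Lemma~\ref{lem1}, for every $a/b\in\FFF$. This
gives $\gg_I h^4$ centres. Each of them satisfies
$$
0<v_0-\frac ab=\frac{e}{bN}\le\frac{2T}{N}\le 2h^{-7/2}.
$$
So centres coming from different fractions have second coordinates at least
$1/(4h^2)-2h^{-7/2}\ge r$ apart. Centres coming from the same fraction have
first coordinates at least $r$ apart. Consequently the open squares of side
$r$ about the centres, with sides parallel to the axes, are pairwise
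disjoint. They lie in $(0,1)\times I$.

Fix $\chi\in C^\infty(\RR)$ supported in $(-\frac12,\frac12)$ and equal to
$1$ on $[-\frac14,\frac14]$. Define
$$
\varphi(u,v):=-\sum\frac{e}{bN}\,(u-u_0)\,
\chi\Big(\frac{u-u_0}{r}\Big)\,\chi\Big(\frac{v-v_0}{r}\Big),
$$
where the sum is over all the selected centres. The summands have disjoint
supports, and $e/(bN)\le 2T/N$. Therefore
$$
\|\varphi\|_k\ll_k \frac TN\,r^{1-k}\ll_k h^{2k-3/2}N^{-1},
$$
which is (\ref{e:norm}).

Now fix a selected centre, and let $x$ be an integer with
$|x/N-u_0|\le r/4$. At the point $(u,v)=(x/N,y/N)$ we have
$$
N\big(uv+\varphi(u,v)\big)
=\frac{xy}{N}-\frac eb\Big(\frac xN-\frac me\Big)
=\frac{x(by-e)}{bN}+\frac mb=\frac{ax+m}{b}.
$$
This is an integer whenever $x$ lies in a certain residue class modulo $b$.
The number of such $x$ is at least $Nr/(2b)-1$, which is $\gg Nh^{-3}$
because $N\ge h^4$. Different centres give different points. So the surface
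contains
$$
\gg_I h^4\cdot Nh^{-3}=Nh
$$
points of $N^{-1}\ZZ^3$, and Proposition~\ref{prop1} is proved.

\section{Upper bounds: Proof of Theorem~\ref{th2}}

We cut $NS$ into caps somewhat larger than those which lead to
(\ref{e:andrews}), and slice each cap by parallel two-dimensional lattice
planes. A determinant argument of the kind used by Bombieri and Pila
\cite{BP} places the lattice points of each slice on a few conics. As in
\cite{CXY}, the determinant is small because all the points lie near one
real quadric. Among conics only parabolas can carry many lattice points,
and we show that they do so only in a small proportion of the caps.

\subsection{Preliminary notes}

Implied constants in this section may depend on $S$, and we may assume that
$N$ is large. Define $L$, $V$, $A$ and $P$ by
\begin{equation}\label{e:param}
\frac NL=N^{\frac{8d}{8(d+1)+\alpha d}},\qquad
V:=\frac{L^{d+1}}{N},\qquad A:=V^{2/d},\qquad
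P:=\Big(\frac NL\Big)^{d-1}.
\end{equation}
Since $V=N^d(L/N)^{d+1}$, a direct calculation shows that
\begin{equation}\label{e:rel}
A\ge1,\qquad (L/N)^\alpha=A^{-4},\qquad L^2/N\to0\quad\text{as }N\to\infty,
\end{equation}
and that
$$
PV^{1-2/d}=N^{d-2}(N/L)^{2/d}=N^{d-2+\frac{16}{8(d+1)+\alpha d}}.
$$
Thus (\ref{e:th2}) amounts to the bound
\begin{equation}\label{e:goal}
Z(S,N)\ll N^\epsilon PV^{1-2/d}.
\end{equation}

Let $\PPP$ be a maximal $L$-separated subset of $NS$. Then $\#\PPP\ll P$,
and $NS$ is covered by the \emph{caps} $\{x\in NS:|x-p|\le L\}$ with
$p\in\PPP$. Let $\nu_p$ be the inner unit normal at $p$, and let $\pi_p$ be
the orthogonal projection onto $\nu_p^\perp$. By Taylor's formula, the
points $x$ of the cap at $p$ satisfy
$$
(x-p)\cdot\nu_p=N^{-1}\big|H_p\pi_p(x-p)\big|^2
+O\big(L^{2+\alpha}N^{-1-\alpha}\big).
$$
Here $H_p:\nu_p^\perp\to\RR^{d-1}$ is a linear isomorphism. Since $S$ is an
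ovaloid, $H_p$ and its inverse are bounded uniformly in $p$ and $N$.

We pass to the affine coordinates $(y,z)\in\RR^{d-1}\times\RR$ given by
$$
y=L^{-1}H_p\pi_p(x-p),\qquad z=NL^{-2}\,(x-p)\cdot\nu_p.
$$
Let $X_p$ be the image of the set of lattice points in the cap. Let
$\Lambda_p$ be the image of $\ZZ^d$ under the linear part of this change of
coordinates. Then $X_p$ lies in a translate of $\Lambda_p$, and
$\det\Lambda_p\asymp V^{-1}$. The set $X_p$ is bounded, uniformly in $p$
and $N$, and by (\ref{e:rel}) there is a constant $K_1$ such that
\begin{equation}\label{e:parab}
\big|z-|y|^2\big|\le K_1A^{-4}\qquad\text{for all }(y,z)\in X_p.
\end{equation}
Since $S$ is strictly convex, $X_p$ is in \emph{convex position}: each of
its points is a vertex of its convex hull. The same then holds for every
subset of $X_p$. In particular, no three points of $X_p$ are collinear.

Let $\lambda_1\le\dots\le\lambda_d$ be the successive minima of
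$\Lambda_p$. Let $\Pi_p$ be the plane spanned by two independent lattice
vectors of lengths $\lambda_1$ and $\lambda_2$, and let $\Delta_p$ be the
determinant of the planar lattice $\Lambda_p\cap\Pi_p$. By Minkowski's
second theorem there is a constant $K_2$ such that
\begin{equation}\label{e:Delta}
\Delta_p\le\lambda_1\lambda_2\le(\lambda_1\cdots\lambda_d)^{2/d}\le K_2/A.
\end{equation}

Fix a constant $R$ such that $R^2\ge4K_2$ and every $X_p$ lies in the ball
of radius $R/2$ about the origin. For $0<t\le1$ put
$$
M_p(t):=\#\big\{(y,z)\in\Lambda_p\setminus\{0\}:\ |y|\le Rt,\ |z|\le R\big\}.
$$

\subsection{Auxiliary lemmas}

The first three lemmas are known.

\begin{lemma}[Andrews \cite{Andrews}]\label{lem2}
Let $j\ge2$, let $\Gamma$ be a lattice in $\RR^j$, and let $K$ be a
$j$-dimensional convex polytope with vertices in $\Gamma$. Then the number
of vertices of $K$ is $O_j\big((\vol K/\det\Gamma)^{(j-1)/(j+1)}\big)$.
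\end{lemma}

\begin{lemma}[Blichfeldt, see {\cite[Chapter III]{Cassels}}]\label{lem3}
Let $\Gamma$ be a lattice in $\RR^j$ and let $K\subset\RR^j$ be compact.
Then $K-K$ contains at least $\vol K/\det\Gamma$ points of $\Gamma$.
\end{lemma}

\begin{lemma}[see {\cite[Theorem 3]{HB}}]\label{lem4}
Let $B\ge1$, and let $F\in\ZZ[x_1,x_2]$ be a quadratic polynomial with
coefficients at most $B$ in absolute value. Suppose that $F=0$ is a
non-degenerate conic other than a parabola. Then it contains
$O_\epsilon(B^\epsilon)$ points of $\ZZ^2\cap[-B,B]^2$.
\end{lemma}

The next lemma controls the short vectors of $\Lambda_p$ on average over
the caps.

\begin{lemma}\label{lem5}
For $0<t\le1$ we have $\sum_{p\in\PPP}M_p(t)\ll PVt^{d-1}$.
\end{lemma}

\noindent\textit{Proof.} A vector counted by $M_p(t)$ is the image of some
$w\in\ZZ^d\setminus\{0\}$ with $|\pi_pw|\ll tL$ and
$|w\cdot\nu_p|\le RL^2/N$. By (\ref{e:rel}) the last bound is less than
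$1/2$. Since $|w|\ge1$, it follows that $|w|\ll tL$.

Fix such a $w$. The normal $\nu_p$ lies in an equatorial band of the unit
sphere of width $O(\delta)$, where $\delta:=L^2/(N|w|)\gg L/N$. The Gauss
map of $S$ is a $C^1$ diffeomorphism onto the sphere, so the normals
$\nu_p$ are $\gg L/N$ apart. Hence the band contains $O(\delta P)$ of them.
Summing over $w$ gives
$$
\sum_{p\in\PPP}M_p(t)\ll P\,\frac{L^2}{N}\sum_{0<|w|\ll tL}\frac1{|w|}
\ll P\,\frac{L^2}{N}\,(tL)^{d-1}=PVt^{d-1}.
$$
\eop

If $M_p(1/A)=0$, then the plane $\Pi_p$ keeps away from the axis of the
paraboloid $z=|y|^2$.

\begin{lemma}\label{lem6}
Suppose that $M_p(1/A)=0$. Then $|z|\le A|y|$ for all $(y,z)\in\Pi_p$.
\end{lemma}

\noindent\textit{Proof.} Otherwise $\Pi_p$ contains a unit vector $e_1$
whose $y$-component has length less than $1/A$. Complete it to an
orthonormal basis $e_1,e_2$ of $\Pi_p$. The rectangle
$$
\{s_1e_1+s_2e_2:\ |s_1|\le R/2,\ |s_2|\le R/(2A)\}
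$$
has area $R^2/A$, which is at least $4\Delta_p$ by (\ref{e:Delta}). By
Minkowski's first theorem it contains a non-zero vector of $\Lambda_p$.
This vector has $|y|\le R/A$ and $|z|\le R$, a contradiction. \eop

We now come to the main estimate.

\begin{lemma}\label{lem7}
Suppose that $M_p(1/A)=0$. Then every translate of $\Pi_p$ contains
$O\big(N^\epsilon(A\Delta_p)^{-1}\big)$ points of $X_p$.
\end{lemma}

\noindent\textit{Proof.} Write $\Delta=\Delta_p$. Let $\Pi$ be a translate
of $\Pi_p$ and put $Y:=X_p\cap\Pi$. By (\ref{e:Delta}) we have
$(A\Delta)^{-1}\gg1$, so we may assume that $\#Y\ge3$. Lemma~\ref{lem2}
with $j=2$ gives $\#Y\ll\Delta^{-1/3}$. If $\Delta\le A^{-3/2}$ then
$\Delta^{-1/3}\le(A\Delta)^{-1}$ and we are done. From now on suppose that
\begin{equation}\label{e:big}
\Delta>A^{-3/2}.
\end{equation}

Put $s:=cA\Delta$, where $c>0$ is a small constant. The set $Y$ consists of
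the vertices of a convex polygon of bounded perimeter. So it splits into
$O(1/s)$ groups of diameter at most $s$. It is enough to prove that each
group $G$ has $O(N^\epsilon)$ elements, and we may assume that $\#G\ge6$.

We first show that $G$ lies on a conic. Take orthonormal coordinates
$(\xi,\zeta)$ on $\Pi$ with origin at a point of $G$. For six points of $G$
let $D$ be the determinant with rows
$$
(1,\ \xi,\ \zeta,\ \xi^2,\ \xi\zeta,\ \zeta^2).
$$
In coordinates with respect to a basis of $\Lambda_p\cap\Pi_p$, the
corresponding determinant is an integer. The change of basis has
determinant $\pm\Delta$ on linear forms and $\pm\Delta^3$ on quadratic
forms. Hence
\begin{equation}\label{e:int}
D\in\Delta^4\ZZ.
\end{equation}

On the other hand, the restriction of $g:=z-|y|^2$ to $\Pi$ is a quadratic
polynomial in $\xi,\zeta$. The plane $\Pi_p$ contains a unit vector with
$z=0$, and on this vector the quadratic part of $g$ takes the value $-1$.
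So one of the monomials $\xi^2,\xi\zeta,\zeta^2$ occurs in $g$ with a
coefficient $\kappa$ such that $|\kappa|\ge1/3$. Replacing the column of
this monomial by the values of $g$ multiplies $D$ by $\kappa$. On $G$ we
have $|\xi|,|\zeta|\le s$, and $g$ is bounded by (\ref{e:parab}). Therefore
$$
|D|\ll s\cdot s\cdot s^2\cdot s^2\cdot A^{-4}
=c^6(A\Delta)^2\Delta^4\ll c^6\Delta^4.
$$
If $c$ is small enough, (\ref{e:int}) forces $D=0$. As the six points were
arbitrary, some non-zero polynomial of degree at most two vanishes on $G$.
No three points of $G$ are collinear. Hence this polynomial defines a
non-degenerate conic $\mathcal{C}$, which is determined by any five points
of $G$.

\medskip

\noindent\textbf{Case (i): $\mathcal{C}$ is not a parabola.} Return to the
original space, where $G$ corresponds to points of $\ZZ^d$ in a lattice
plane. Take one of them as the origin, and choose a reduced basis of the
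lattice in this plane. The points then have integer coordinates of size
$O(N)$. By Cramer's rule applied to five of them, $\mathcal{C}$ has an
equation with integer coefficients of size $N^{O(1)}$. Lemma~\ref{lem4}
gives $\#G\ll N^\epsilon$.

\medskip

\noindent\textbf{Case (ii): $\mathcal{C}$ is a parabola.} Parametrise
$\mathcal{C}$ by a quadratic polynomial map $\gamma:\RR\to\Pi$. The points
of $G$ correspond to values of $\tau$ with
$$
|\gamma(\tau)|^2\le R^2\qquad\text{and}\qquad
|g(\gamma(\tau))|\le K_1A^{-4}.
$$
These are polynomial inequalities of degree at most four, so they define
$O(1)$ compact intervals. Consider one which is not a single point. After
an affine change of $\tau$ we may assume that it is $[-1,1]$. Write
$$
\gamma(\tau)=\gamma_0+\gamma_1\tau+\gamma_2\tau^2,\qquad\gamma_i=(y_i,z_i).
$$
Then $|y_0|\le R$ and $\gamma_1,\gamma_2\in\Pi_p$. The polynomial
$g(\gamma(\tau))$ is $O(A^{-4})$ on $[-1,1]$, and hence so are its
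coefficients. Those of $\tau^4$, $\tau^2$ and $\tau$ give
$$
|y_2|^2\ll A^{-4},\qquad
\big|z_2-|y_1|^2-2y_0\cdot y_2\big|\ll A^{-4},\qquad
|z_1-2y_0\cdot y_1|\ll A^{-4}.
$$
The first inequality and Lemma~\ref{lem6} show that $|\gamma_2|\ll A^{-1}$.
The second then gives $|y_1|\ll A^{-1/2}$, and the third gives
$|z_1|\ll A^{-1/2}$. So the arc $\gamma([-1,1])$ lies in a parallelogram of
area at most
$$
4|\gamma_1||\gamma_2|\ll A^{-3/2}.
$$
By (\ref{e:big}) this is $O(\Delta)$. Lemma~\ref{lem2} now shows that the
arc contains $O(1)$ points of $G$. Thus $\#G\ll1$ in this case. \eop

\subsection{Proof of Theorem~\ref{th2}}

We have $Z(S,N)\le\sum_{p\in\PPP}\#X_p$. We sort the caps into three
classes:
\begin{itemize}
\item Class I: the set $X_p$ lies in an affine hyperplane.
\item Class II: the cap is not in class I, and $M_p(1/A)\ge1$.
\item Class III: the cap is not in class I, and $M_p(1/A)=0$.
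\end{itemize}
We show that each class contributes no more than the right hand side of
(\ref{e:goal}).

\vspace{2ex}\textbf{Caps of class I.} Let $K$ be the convex hull of $X_p$
and let $j\le d-1$ be its dimension. If $j\le1$ then $\#X_p\le2$. Otherwise
let $\Gamma$ be the intersection of $\Lambda_p$ with the linear span of
$K-K$. This is a lattice of rank $j$. Since $K-K$ lies in the ball of
radius $R$, Lemma~\ref{lem3} gives $\vol K/\det\Gamma\le1+M_p(1)$, the
volume being $j$-dimensional. As $(j-1)/(j+1)\le1-2/d$, Lemma~\ref{lem2}
yields
$$
\#X_p\ll 1+M_p(1)^{1-2/d}.
$$
By H\"older's inequality and Lemma~\ref{lem5} with $t=1$, the caps of
class I contribute
$$
\ll P+P^{2/d}(PV)^{1-2/d}\ll PV^{1-2/d}.
$$

\vspace{2ex}\textbf{Caps of class II.} By Lemma~\ref{lem5} with $t=1/A$,
the number of these caps is
$$
\ll PVA^{1-d}=PV^{-1+2/d}.
$$
For each of them Lemma~\ref{lem2} with $j=d$ gives
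$\#X_p\ll V^{1-2/(d+1)}$. So together they contribute
$$
\ll PV^{\frac2d-\frac2{d+1}}\le PV^{1-2/d},
$$
where we used that $d\ge3$.

\vspace{2ex}\textbf{Caps of class III.} The differences of points of $X_p$
include $d$ linearly independent vectors of $\Lambda_p$ of length at most
$R$. So $\Lambda_p$ has a fundamental domain of diameter $O(1)$. It follows
that any ball of radius $2R$ contains $O(V)$ points of any translate of
$\Lambda_p$.

Suppose that $X_p$ meets exactly $n$ translates of $\Pi_p$, and choose one
point of $X_p$ on each. By Lemma~\ref{lem3}, the lattice
$\Lambda_p\cap\Pi_p$ has $\gg\Delta_p^{-1}$ vectors of length at most $R$.
Adding these vectors to the chosen points gives $\gg n\Delta_p^{-1}$
distinct points of one translate of $\Lambda_p$. All of them lie within
$2R$ of the origin. Hence $n\ll V\Delta_p$, and Lemma~\ref{lem7} gives
$$
\#X_p\ll V\Delta_p\cdot\frac{N^\epsilon}{A\Delta_p}=N^\epsilon V^{1-2/d}.
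$$
As there are $O(P)$ caps, class III contributes
$O(N^\epsilon PV^{1-2/d})$.

\medskip

Adding the three contributions gives (\ref{e:goal}), and Theorem~\ref{th2}
follows. Corollary~\ref{cor2} is the case $d=3$, $\alpha=1$.

\end{document}
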